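\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A Subcubic Bound for Voronoi Diagrams\\ in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Voronoi diagrams of $n$ simple objects in $\R^3$ are conjectured to have nearly quadratic complexity. Already for lines in the Euclidean metric, however, the best known upper bound has been Sharir's nearly cubic bound from 1994, which holds for arbitrary lower envelopes. The situation is similar for the number of changes in the Delaunay triangulation of $n$ points that move algebraically in the plane.

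In this paper we prove a bound of $O(n^{3-\delta})$, with $\delta>0$, for both problems. More generally, it holds for every three-dimensional abstract Voronoi diagram in general position that is given by semialgebraic functions of constant description complexity and whose regions are simply connected for every subset of the sites.
\end{abstract}

\section{Introduction}

The Voronoi diagram of a set of sites subdivides space according to which site is nearest. In the plane its size is controlled by topology. For all the usual kinds of sites and distances the regions are connected, so their adjacency graph is planar and the diagram has linear complexity. Klein's theory of \emph{abstract} Voronoi diagrams \cite{Klein} turns this into an axiom: the regions have to be connected for every subset of the sites.

In $\R^3$ any two regions may be adjacent, even if the sites are points. It is a long-standing conjecture that the complexity is never much larger than quadratic. But it has been an open problem whether the shape of the regions implies \emph{any} subcubic bound. We answer this question using the following analogue of Klein's axiom.

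\begin{definition}\label{def:system}
A \emph{Voronoi system} is a finite set $S$ of \emph{sites} together with continuous functions $f_p:\R^3\to\R$, $p\in S$, such that for all $p\in T\subseteq S$ the \emph{region}
\[V_p(T):=\{x\in\R^3\mid f_p(x)<f_q(x)\text{ for all }q\in T\setminus\{p\}\}\]
is simply connected. (In particular, it is non-empty and path-connected.)

The system has \emph{description complexity} at most $b$ if the graph of each $f_p$ is defined by a Boolean combination of at most $b$ polynomial inequalities of degree at most $b$.
\end{definition}

We think of $f_p$ as the distance from $p$. The \emph{cells} of the Voronoi diagram are the maximal connected sets on which the set of nearest sites is constant, and their number is the \emph{complexity} of the diagram. Several well-known problems are of this form:
\begin{itemize}
\item The sites may be pairwise disjoint lines, segments, triangles or other convex sets, and the distance may come from any norm. The case of lines or segments in the Euclidean metric is Problem~3 of The Open Problems Project \cite{TOPP}.
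\item For points moving in the plane we regard time as the third coordinate. The vertices of the diagram are then the flips in the Delaunay triangulation. Bounding their number is Problem~2 of \cite{TOPP}.
\item The free space of a convex body that translates among disjoint convex obstacles is bounded by a level set of $\min_p f_p$. See Agarwal, Pach and Sharir \cite{APS} for a survey.
\end{itemize}

Let us recall the known bounds. By Sharir \cite{Sharir} the lower envelope of $n$ trivariate functions of constant description complexity has complexity $O(n^{3+\eta})$ for every $\eta>0$. Nearly quadratic bounds for Voronoi diagrams were obtained for polyhedral distance functions by Chew, Kedem, Sharir, Tagansky and Welzl \cite{CKSTW} and by Koltun and Sharir \cite{KS04}, and for lines with a bounded number of directions in \cite{KS03}.

For moving points a nearly cubic bound can be found in Albers, Guibas, Mitchell and Roos \cite{AGMR}. Rubin \cite{Rubin} proved a nearly quadratic bound if any four points are cocircular at most three times and any three are collinear at most twice. This covers motion along lines at unit speed. Free spaces among polyhedral obstacles are nearly quadratic if the moving body is a polytope \cite{AronovSharir} or a ball \cite{AgarwalSharir}. Abstract Voronoi diagrams in $\R^3$ were studied by L\^e \cite{Le} under strong assumptions on the intersections of the bisectors. To our knowledge, no subcubic bound was known for arbitrary lines or for general algebraic motion.

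\medskip
A \emph{nearest triple} is a set of three sites which at some point are strictly nearer than all other sites. Our first result needs no assumption of general position.

\begin{theorem}\label{thm:triples}
For every $b$ there is $\eps>0$ such that every Voronoi system with $n$ sites and description complexity at most $b$ has $O(n^{3-\eps})$ nearest triples.
\end{theorem}

One triple may contribute many edges to the diagram, so a further argument is needed to obtain the main result:

\begin{theorem}\label{thm:main}
For every $b$ there is $\delta>0$ such that the diagram of every Voronoi system in general position with $n$ sites and description complexity at most $b$ has complexity $O(n^{3-\delta})$.
\end{theorem}

Our $\delta$ comes from a Ramsey number and is extremely small. The conjectured nearly quadratic bound remains open.

\medskip
The role that the non-planarity of $K_{3,3}$ plays in the plane is taken by a coloured Tverberg theorem of Vre\'cica and \v Zivaljevi\'c \cite{VZ}. The idea of combining a theorem of this kind with extremal hypergraph theory goes back to B\'ar\'any, F\"uredi and Lov\'asz \cite{BFL}; see also Dey and Pach \cite{DP}. Ramsey's theorem was used to draw complexes inside sets of bounded topological complexity by Matou\v sek \cite{MatousekHelly} and by Goaoc, Pat\'ak, Pat\'akov\'a, Tancer and Wagner \cite{GPPTW}. To pass from triples to vertices we use the charging scheme of Halperin and Sharir \cite{HS,Sharir} together with a decomposition theorem of Agarwal, Ezra and Sharir \cite{AES}.

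\medskip
Section~\ref{sec:systems} contains notation and the main examples. In Section~\ref{sec:triples} we prove Theorem~\ref{thm:triples}. In Section~\ref{sec:complexity} we deduce Theorem~\ref{thm:main} and apply the results to the three problems above.

\section{Voronoi Systems}\label{sec:systems}

For $I\subseteq T\subseteq S$ we consider the open set
\[V_I(T):=\{x\in\R^3\mid f_p(x)<f_q(x)\text{ for all }p\in I,\ q\in T\setminus I\}.\]
Thus a $3$-set $I$ is a nearest triple of $T$ if and only if $V_I(T)\neq\emptyset$. Every subset $T$ of a Voronoi system $S$ is again a Voronoi system, and a nearest triple of $S$ that is contained in $T$ is a nearest triple of $T$.

The words ``constant'' and ``bounded'' and the $O$-notation always refer to a fixed value of $b$. We use the following standard facts from \cite{BPR}. Closures, projections and Boolean combinations of a bounded number of semialgebraic sets of constant description complexity have constant description complexity. Such sets have boundedly many connected components, and they admit triangulations and cylindrical decompositions of bounded size.

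\begin{example}\label{ex:convex}
Let the sites be non-empty, pairwise disjoint, closed convex subsets of $\R^3$. Let $B$ be a compact convex set with the origin in its interior and let $\|\cdot\|$ be its gauge function, which need not be symmetric. Then the functions $f_p(x):=\min_{y\in p}\|y-x\|$ form a Voronoi system.

Indeed, $V_p(T)$ contains $p$. For each $x\in V_p(T)$ there is $y\in p$ with $\|y-x\|<f_q(x)$ for all $q\in T\setminus\{p\}$. This condition is open in $x$ and convex in $y$. So by a partition of unity we can choose $y=y(x)$ continuously. Every point $z$ on the segment from $x$ to $y$ satisfies
\[f_q(z)\geq f_q(x)-\|z-x\|>\|y-x\|-\|z-x\|=\|y-z\|\geq f_p(z).\]
Hence the identity of $V_p(T)$ is homotopic to a map into the convex set $p$, and $V_p(T)$ is contractible.
\end{example}

\begin{example}\label{ex:kinetic}
Let the sites be continuous trajectories $p:\R\to\R^2$ that never collide. For $y\in\R^2$ and $t\in\R$ let $f_p(y,t):=|y-p(t)|^2$. At each time $t$ the slice of $V_p(T)$ is a convex set containing $p(t)$. So $V_p(T)$ deformation retracts onto the graph of $p$, and we obtain a Voronoi system.
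\end{example}

\begin{example}
Theorem~\ref{thm:triples} fails without the condition on the regions. The $3m$ functions $(x_i-j)^2$ with $1\leq i\leq 3$ and $1\leq j\leq m$ have at least $m^3$ nearest triples.
\end{example}

\subsection{General position}

For $I\subseteq S$ let $J_I$ be the set of points at which all $f_p$ with $p\in I$ agree. We denote their common value on $J_I$ by $f_I$.

\begin{definition}\label{def:genpos}
A semialgebraic Voronoi system is \emph{in general position} if the following conditions hold:
\begin{enumerate}
\item $\dim J_I\leq 4-|I|$ for all non-empty $I$. In particular, $J_I=\emptyset$ for $|I|\geq5$.
\item If $|Q|=4$ and $v\in J_Q$, then the functions $f_q$, $q\in Q$, are $C^1$ near $v$ and their gradients at $v$ are affinely independent.
\end{enumerate}
\end{definition}

In this case every cell has one, two, three or four nearest sites. Accordingly it is a region, a \emph{wall}, an \emph{edge} or a \emph{vertex}.

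\section{Nearest triples}\label{sec:triples}

Throughout this section $S$ is a Voronoi system of description complexity at most $b$. We will show that the hypergraph of its nearest triples has no large complete tripartite subhypergraph. Three known theorems are needed.

Let $K_{5,5,5}$ be the join of three sets of five points each. This is the $2$-dimensional simplicial complex whose triangles contain one vertex from each of the three classes.

\begin{theorem}[Vre\'cica and \v Zivaljevi\'c \cite{VZ}]\label{thm:tverberg}
For every continuous map $K_{5,5,5}\to\R^3$ there are three pairwise vertex-disjoint triangles whose images have a common point.
\end{theorem}

The theorem is often stated for three disjoint faces. Such faces can always be enlarged to disjoint triangles.

\begin{theorem}[Product Ramsey theorem, cf.\ {\cite[Section 5.1]{GRS}}]\label{thm:ramsey}
For all $k,m,\ell$ there is $t$ with the following property. Let $A_1,A_2,A_3$ be sets of size $t$, and colour the triples $(X_1,X_2,X_3)$ of $k$-subsets $X_i\subseteq A_i$ with $\ell$ colours. Then there are $m$-subsets $B_i\subseteq A_i$ such that all triples with $X_i\subseteq B_i$ for $i=1,2,3$ have the same colour.
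\end{theorem}

\begin{theorem}[Erd\H os \cite{Erdos}]\label{thm:erdos}
Fix $t\geq2$. If a $3$-uniform hypergraph on $n$ vertices contains no complete tripartite hypergraph with classes of size $t$, then it has $O(n^{3-1/t^2})$ edges.
\end{theorem}

\subsection{Grids and frames}

\begin{definition}
A \emph{grid} of size $t$ consists of three disjoint $t$-subsets $A_1,A_2,A_3$ of $S$, the \emph{classes}, such that every triple $I$ with one site in each class is a nearest triple of $S$.
\end{definition}

Given a grid, we fix a linear order on each class and a point $x_I\in V_I(S)$ for each such triple $I$. If $e$ is a pair of sites from two different classes and $u$ lies in the third class, we write $x_{e,u}$ for $x_{e\cup\{u\}}$. By definition,
\begin{equation}\label{eq:member}
x_{e,u}\in V_e(T)\qquad\text{whenever } e\subseteq T\subseteq S\setminus\{u\}.
\end{equation}

\begin{definition}
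A \emph{frame} is a choice of nine sites from each class. In each class, the five chosen sites in odd positions are called \emph{principal}. Let $T$ be the set of all $15$ principal sites.

A \emph{step} of the frame is a triple $(e,c,z)$. Here $e$ is a pair of principal sites from different classes, $c$ is a principal site from the third class, and $z$ is a neighbour of $c$ among the nine chosen sites of that class. The step is \emph{free} if $x_{e,c}$ and $x_{e,z}$ lie in the same connected component of $V_e(T\setminus\{c\})$.
\end{definition}

A frame has $75\cdot8=600$ steps. We identify the steps of different frames by the positions of their sites.

\begin{lemma}\label{lem:frame}
There is $t=t(b)$ such that every grid of size $t$ has a frame in which all steps are free.
\end{lemma}

\begin{proof}
There is a constant $\beta\geq1$ such that $V_e(T')$ has at most $\beta$ components whenever $e\subseteq T'\subseteq S$ and $|T'|=14$. Colour each frame by its set of free steps. This uses at most $2^{600}$ colours. By Theorem~\ref{thm:ramsey}, if $t$ is large enough, there are subsets $B_i\subseteq A_i$ of size $\beta+8$ such that all frames inside $B_1,B_2,B_3$ have the same colour. It thus suffices to show that each step is free in at least one of these frames.

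So fix the positions of a step $(e,c,z)$. By symmetry we may assume that $c$ and $z$ belong to the third class, where they occupy the positions $i$ and $i+1$ in some order. Choose nine sites from each of $B_1$ and $B_2$. For the remaining seven positions in the third class choose the first $i-1$ and the last $8-i$ elements of $B_3$. These choices already determine $e$ and the $14$-element set $T'=T\setminus\{c\}$.

There are $\beta+1$ unused sites $u\in B_3$, and by \eqref{eq:member} all the corresponding points $x_{e,u}$ lie in $V_e(T')$. Hence two of these sites give points in the same component. Putting them into the positions $i$ and $i+1$ yields a frame in which the step is free.
\end{proof}

\subsection{Drawing the complex $K_{5,5,5}$}

\begin{lemma}\label{lem:drawing}
Consider a frame in which all steps are free, and let $K$ be the copy of $K_{5,5,5}$ on its set $T$ of principal sites. Then there is a continuous map $g:K\to\R^3$ with the following property: for every triangle $I$ of $K$ and every point $x$ in its image there are distinct $p,q\in I$ and a site $c\in T\setminus\{p,q\}$ such that
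\[x\in V_p(T\setminus\{q,c\}).\]
\end{lemma}

\begin{proof}
We first choose paths and discs in $\R^3$ and then assemble $g$ from them.

\smallskip
\emph{Paths.} Let $e$ be an edge of $K$, and let $u_1<\dots<u_9$ be the sites of the frame in the class that does not meet $e$. For each step $(e,c,z)$ choose a path between $x_{e,c}$ and $x_{e,z}$ in $V_e(T\setminus\{c\})$. This is possible since the step is free and the set is open. Concatenating these eight paths gives a path $\Pi_e$ that visits $x_{e,u_1},\dots,x_{e,u_9}$ in this order.

\smallskip
\emph{Spokes.} For each $p\in T$ choose a point $o_p\in V_p(T)$. Since regions are path-connected, we can choose the following paths, which we call the spokes of $p$:
\begin{itemize}
\item for each triangle $I=\{p,q,c\}$ of $K$, one path from $o_p$ to $x_I$ in $V_p(T\setminus\{q,c\})$;
\item for each edge $e=\{p,q\}$ of $K$ and each non-principal site $z$ of the frame in the third class, one path from $o_p$ to $x_{e,z}$ in $V_p(T\setminus\{q\})$.
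\end{itemize}
The endpoints lie in the stated regions by \eqref{eq:member}.

\smallskip
\emph{Discs.} Let $(e,c,z)$ be a step, let $p\in e$ and write $e=\{p,q\}$. The path of this step and the spokes from $o_p$ to $x_{e,c}$ and $x_{e,z}$ form a loop. Both $V_e(T\setminus\{c\})$ and $V_p(T\setminus\{q\})$ are subsets of $V_p(T\setminus\{q,c\})$, so the loop lies in this region. As the region is simply connected, the loop extends to a map of a disc into $V_p(T\setminus\{q,c\})$.

\smallskip
Now consider the barycentric subdivision of $K$. Its vertices correspond to the vertices $p$, the edges $e$ and the triangles $I$ of $K$. We map them to $o_p$, $x_{e,u_2}$ and $x_I$, respectively. The edges $(p,e)$ and $(p,I)$ of the subdivision are mapped along the corresponding spokes of $p$. An edge $(e,I)$ is mapped along the part of $\Pi_e$ between $x_{e,u_2}$ and $x_I$. This defines $g$ on the $1$-skeleton of the subdivision.

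Finally, let $(p,e,I)$ be a triangle of the subdivision, with $e=\{p,q\}\subset I$. Its side $(e,I)$ is mapped to a concatenation of paths of steps $(e,c,z)$. Subdivide this side accordingly and cone the subdivision from the corner $p$. We map the new edges along the spokes of $p$ and each new triangle by the disc chosen above. This extends $g$ continuously, and the image of $(p,e,I)$ is covered by the regions $V_p(T\setminus\{q,c\})$.
\end{proof}

\begin{proposition}\label{prop:nogrid}
The system $S$ has no grid of size $t(b)$.
\end{proposition}

\begin{proof}
Otherwise Lemmas~\ref{lem:frame} and~\ref{lem:drawing} yield a map $g:K\to\R^3$ as above. By Theorem~\ref{thm:tverberg} there are pairwise disjoint triangles $I_1,I_2,I_3$ whose images contain a common point $x$. For $i=1,2,3$ choose $p_i,q_i\in I_i$ and $c_i\in T$ with $x\in V_{p_i}(T\setminus\{q_i,c_i\})$. We may assume that
\[f_{p_1}(x)\leq f_{p_2}(x)\leq f_{p_3}(x).\]
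The sites $p_1$ and $p_2$ are distinct, and since the triangles are disjoint neither of them equals $p_3$ or $q_3$. At least one of them, say $p_j$, also differs from $c_3$. Then $x\in V_{p_3}(T\setminus\{q_3,c_3\})$ implies $f_{p_3}(x)<f_{p_j}(x)$, which contradicts the ordering.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triples}]
By Proposition~\ref{prop:nogrid} we can apply Theorem~\ref{thm:erdos} to the hypergraph of nearest triples. This gives the claim with $\eps=1/t(b)^2$.
\end{proof}

\section{The complexity of the diagram}\label{sec:complexity}

From now on $S$ is in general position, $n=|S|$, and $\eps\leq1$ is the constant from Theorem~\ref{thm:triples}. We will apply that theorem to many small subsets of $S$, each of which describes one part of the diagram.

\subsection{Cuttings}

\begin{theorem}[Agarwal, Ezra and Sharir \cite{AES}]\label{thm:aes}
Let $\eta>0$, and let $h$ be the pointwise minimum of $r$ trivariate functions of constant description complexity. Then the part of $\R^4$ below the graph of $h$ has a vertical decomposition into $O(r^{3+\eta})$ semialgebraic cells of constant description complexity. The implied constant also depends on $\eta$.
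\end{theorem}

We only use the following consequence. Any finite set of points strictly below the graph of $h$ can be covered by $O(r^{3+\eta})$ sets of constant description complexity, each contained in $\{(x,y)\mid y\leq h(x)\}$. For this purpose the general position assumptions of \cite{AES} are no restriction: we may perturb the functions slightly downwards over a large ball and keep only the parts of the cells over that ball.

The \emph{lift} of a vertex $v$ of the diagram is the point $(v,\min_{p\in S}f_p(v))\in\R^4$. The \emph{conflict list} of a set $\tau\subseteq\R^4$ is
\[S_\tau:=\{p\in S\mid f_p(x)\leq y\text{ for some }(x,y)\in\tau\}.\]

\begin{lemma}\label{lem:cutting}
Let $\eta>0$, let $2\leq r\leq n/16$, and let $W$ be a set of vertices of the diagram. Then there are $O(r^{3+\eta})$ sets $\tau\subseteq\R^4$ of constant description complexity which cover the lifts of at least half of $W$ and satisfy $|S_\tau|=O((n/r)\log r)$.
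\end{lemma}

\begin{proof}
Form a set $R$ by drawing $r$ sites independently and uniformly. A given vertex has one of its four sites in $R$ with probability at most $4r/n\leq1/4$. By Markov's inequality, with probability at least $1/2$, at least half of the vertices in $W$ have no site in $R$.

The conflict lists of all sets of a given description complexity form a set system of bounded VC-dimension; see \cite[Chapter 10]{MatousekBook}. By the $\varepsilon$-net theorem of Haussler and Welzl \cite{HW} there is a constant $C$ such that, with probability at least $3/4$, the set $R$ meets every such list with more than $C(n/r)\log r$ elements. Fix an $R$ with both properties, and let $h:=\min_{p\in R}f_p$.

The lift of a vertex with no site in $R$ lies strictly below the graph of $h$. Raise each of these lifts by a small amount, and cover the raised points by sets $\tau_0$ as above. Replace each $\tau_0$ by
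\[\tau:=\{(x,y)\mid (x,y')\in\tau_0\text{ for some }y'>y\}.\]
These sets cover the lifts themselves. They lie strictly below the graph of $h$, so $S_\tau\cap R=\emptyset$. The bound on $|S_\tau|$ follows.
\end{proof}

\subsection{Counting vertices}

A \emph{tie} is a pair $(v,Q)$ with $Q\subseteq S$, $|Q|=4$ and $v\in J_Q$. Its \emph{level} is the number of sites $p$ with $f_p(v)<f_Q(v)$. The vertices of the diagram are the ties of level $0$.

We say that a point lies \emph{to the right} of another if its first coordinate is larger. Following \cite{HS,Sharir}, the \emph{index} of $(v,Q)$ is the number of points of $J_Q$ to the right of $v$. It does not depend on the sites outside $Q$. Since $J_Q$ is finite and has constant description complexity, there is a constant $s$ with $|J_Q|\leq s$. So every index is less than $s$.

\begin{lemma}[Cf.\ \cite{Sharir}]\label{lem:local}
Let $(v,Q)$ be a vertex. Then there is $d\in Q$ such that $I:=Q\setminus\{d\}$ has the following properties:
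\begin{enumerate}
\item Near $v$ the set $J_I$ is a curve that can be parametrised by the first coordinate.
\item Immediately to the right of $v$ we have $f_d<f_I$ on this curve.
\item $I$ is a nearest triple of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Definition~\ref{def:genpos} the map $\Phi=(f_q)_{q\in Q}:\R^3\to\R^Q/\R(1,1,1,1)$ is a local $C^1$-diffeomorphism at $v$, and $\Phi(v)=0$. For $d\in Q$ and small $|\lambda|$ let $\gamma_d(\lambda):=\Phi^{-1}(-\lambda\mathbf e_d)$, where $\mathbf e_d$ is the unit vector. Near $v$ the set $J_{Q\setminus\{d\}}$ is exactly this curve, and along it $f_d-f_{Q\setminus\{d\}}=-\lambda$.

The four vectors $\gamma_d'(0)$ span $\R^3$ and sum to zero. Hence one of them has a positive first coordinate, and this $d$ has the first two properties. For small $\lambda<0$ we have $\gamma_d(\lambda)\in V_I(S)$, which gives the third.
\end{proof}

\begin{proposition}\label{prop:vertices}
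The diagram has $O(n^{3-\delta})$ vertices, where $\delta=(\eps/20)^s$.
\end{proposition}

\begin{proof}
Let $N_j(n)$ be the largest number of vertices of index less than $j$ in a Voronoi system in general position with at most $n$ sites and description complexity at most $b$. Let $\delta_j:=(\eps/20)^j$. We prove by induction that $N_j(n)=O(n^{3-\delta_j})$ for $0\leq j\leq s$. This is clear for $j=0$, since $N_0=0$.

Assume the claim for some $j<s$. Let $n$ be large, and let $W$ be the set of vertices of $S$ of index at most $j$. Put
\[k:=n^{\delta_j/8},\qquad r:=\lceil n/k\rceil,\qquad \eta:=\eps\delta_j/40\]
and apply Lemma~\ref{lem:cutting}. All conflict lists have size at most $m$, where $m\geq2$ is an integer with $m=O(k\log n)$. It suffices to count the vertices in $W$ whose lifts are covered.

Assign to each such vertex $(v,Q)$ a pair $(\tau,I)$, where $\tau$ contains the lift of $v$ and $I=Q\setminus\{d\}$ is as in Lemma~\ref{lem:local}. Then $I\subseteq S_\tau$, so $I$ is a nearest triple of $S_\tau$. By Theorem~\ref{thm:triples}, applied to each $S_\tau$, the number of pairs that occur is
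\begin{equation}\label{eq:terminal}
O(r^{3+\eta}m^{3-\eps})=O(n^{3+\eta}k^{-\eps}\log^3n)=O(n^{3-\eps\delta_j/10}\log^3n).
\end{equation}

For each of these pairs consider the set
\[\Gamma_{\tau,I}:=\{x\in J_I\mid (x,f_I(x))\in\tau\}.\]
It contains all vertices assigned to $(\tau,I)$, and it has dimension at most $1$ and constant description complexity. A cylindrical decomposition partitions it into $O(1)$ points and open arcs, such that on each arc the first coordinate is constant or strictly monotone. By Lemma~\ref{lem:local}, an arc containing a vertex assigned to $(\tau,I)$ is of the monotone kind.

Call a vertex assigned to $(\tau,I)$ \emph{terminal} if it is one of the points of this partition, or if it is the rightmost vertex assigned to $(\tau,I)$ on its arc. Each pair has $O(1)$ terminal vertices. So their total number is bounded by \eqref{eq:terminal}.

Now suppose that $(v,Q)$ is not terminal. Then its arc contains a vertex $w$ to the right of $v$ which is assigned to the same pair. The sites of $I$ are nearest at $w$, so $f_d(w)\geq f_I(w)$. On the other hand, $f_d<f_I$ on the arc immediately to the right of $v$. By continuity the arc contains a point $v'\in J_Q$ to the right of $v$. The tie $(v',Q)$ has index less than $j$. Its level is at most $m$, because $(v',f_Q(v'))\in\tau$. We charge $v$ to this tie. Each tie is charged at most $s$ times.

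It remains to count the ties of index less than $j$ and level at most $m$. We use the sampling argument of Clarkson and Shor \cite{CS}. Keep each site independently with probability $1/m$. Each of these ties becomes a vertex of the diagram of the sample, with the same index, with probability at least
\[m^{-4}(1-1/m)^m\geq\frac1{4m^4}.\]
The sample never has more than $N_j(n)$ vertices of index less than $j$. Hence the number of vertices that are not terminal is at most
\begin{equation}\label{eq:nonterminal}
4sm^4N_j(n)=O(n^{3-\delta_j/2}\log^4n).
\end{equation}
Both \eqref{eq:terminal} and \eqref{eq:nonterminal} are $O(n^{3-\eps\delta_j/20})$. This completes the induction, and the case $j=s$ is the assertion.
\end{proof}

\subsection{Edges and walls}

\begin{lemma}\label{lem:incident}
Every vertex and every edge meets the closures of only $O(1)$ cells.
\end{lemma}

\begin{proof}
Let $E$ be a vertex or an edge, and let $I$ be its set of nearest sites. In the open neighbourhood $V_I(S)$ of $E$, every point has the same nearest sites in $S$ as in $I$. Take a semialgebraic triangulation of $\R^3$ into $O(1)$ open simplices that is compatible with the diagram of $I$.

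The set $E$ is a connected subset of $J_I$, which is a union of simplices of dimension at most $1$. So $E$ meets each open $1$-simplex in at most two intervals. It therefore consists of $O(1)$ connected pieces, each contained in a single open simplex.

Fix such a piece and an open simplex $\sigma$ whose closure contains it. For every point $x$ of the piece, the points of $\sigma$ close to $x$ belong to a single cell of the diagram of $S$. This cell is locally constant as a function of $x$, and hence constant on the piece. Every cell whose closure meets $E$ arises in this way from some piece and some $\sigma$.
\end{proof}

We can now complete the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are $n$ regions, and by Proposition~\ref{prop:vertices} there are $O(n^{3-\delta})$ vertices. Note that $\delta\leq\eps\leq1$.

An edge or wall with nearest sites $I$ is a component of $J_I\cap V_I(S)$, which is open in $J_I$. So either it is a whole component of $J_I$, or its closure contains a point with more nearest sites. There are $O(1)$ cells of the first kind for each $I$. This accounts for $O(n^2)$ walls and, by Theorem~\ref{thm:triples}, for $O(n^{3-\eps})$ edges.

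Every other edge has a vertex in its closure. By Lemma~\ref{lem:incident} there are thus $O(n^{3-\delta})$ edges in total. The closure of every other wall meets an edge or a vertex, and the same lemma shows that there are $O(n^{3-\delta})$ walls.
\end{proof}

Together with Examples~\ref{ex:convex} and~\ref{ex:kinetic} this yields the bounds announced in the introduction. In each of them the saving in the exponent is positive and depends only on the description complexity.

\begin{corollary}[{Cf.\ \cite[Problem 3]{TOPP}}]
The Euclidean Voronoi diagram of $n$ pairwise disjoint lines, segments or triangles in general position in $\R^3$ has complexity $O(n^{3-\delta})$. The same holds for any pairwise disjoint closed convex sites and any convex distance function of constant description complexity, provided that the system is in general position.
\end{corollary}

\begin{corollary}[{Cf.\ \cite[Problem 2]{TOPP}}]
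Let $n$ points move in the plane without collisions along continuous semialgebraic trajectories of constant description complexity, and assume general position. Then their Delaunay triangulation undergoes $O(n^{3-\delta})$ flips.
\end{corollary}

\begin{proof}
A flip at time $t$ occurs when four points lie on a circle with no point inside. If $y$ is the centre of this circle, then $(y,t)$ is a vertex of the diagram from Example~\ref{ex:kinetic}.
\end{proof}

\begin{corollary}
Let $P_1,\dots,P_n\subset\R^3$ be pairwise disjoint closed convex sets and let $B$ be a convex body, all of constant description complexity. Assume that the boundaries of any three of the Minkowski sums $P_i+B$ have finitely many common points and that no four have a common point. Then the union of these sums has $O(n^{3-\eps})$ vertices.
\end{corollary}

\begin{proof}
We may assume that the origin lies in the interior of $B$. In Example~\ref{ex:convex} use the gauge function of $-B$. Then $P_i+B$ is the set $\{f_{P_i}\leq1\}$, and its boundary is $\{f_{P_i}=1\}$. A vertex of the union lies on three of the boundaries and outside all other sums. So its three sites form a nearest triple. Each triple gives $O(1)$ vertices, and Theorem~\ref{thm:triples} applies.
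\end{proof}

\end{document}
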